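# Shokurov's irrationality criterion for conic bundle fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a standard conic bundle over a smooth complex projective threefold $S$, with discriminant $\Delta$, is irrational whenever $2K_S+\Delta$ is pseudo-effective. This settles the four-dimensional case of Ahmadinezhad and Okada's extension of Shokurov's irrationality conjecture. The proof extracts the canonical divisor $K_S+\frac12\Delta$ of the associated maximal order from the quantum connection. It does not use minimal models of the base.

## 1. Introduction

We work over $\mathbb C$. Let $S$ be a smooth projective variety of dimension $m\ge2$. A *conic bundle* $\pi:X\to S$ will mean a smooth divisor $X=\{\kappa=0\}$ in the bundle of lines $\mathbb P(\mathcal E)$, where $\mathcal E$ has rank three and $\kappa:\operatorname{Sym}^2\mathcal E\to L$ takes values in a line bundle. Its discriminant is $\Delta=\operatorname{div}(\det\kappa)$. We call it *extremal* if $\rho(X)=\rho(S)+1$. Every standard conic bundle is of this kind [Pr, §3]. We do not need flatness.

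The even Clifford algebra $\mathcal A$ of a standard conic bundle is a maximal order, ramified along $\Delta$ with index two. Chan and Kulkarni [CK] study an order through its canonical divisor, which here is
$$K_{\mathcal A}=K_S+\tfrac12\Delta .$$
They play numerical conditions on this divisor against the Artin–Mumford description of ramification by cyclic covers [AM]. We use the same divisor to study rationality.

### Previous results

Shokurov [Sh, Conjecture 10.3] conjectured that a standard conic bundle threefold with $|2K_S+\Delta|\ne\emptyset$ is irrational. Ahmadinezhad and Okada [AO, Conjecture 1.6] conjectured the same in every dimension.

* Cavenaghi, Katzarkov, Pomerleano and Zhang [CKPZ] recently proved the threefold case. They reduce to a smooth base surface on which $K_{\mathcal A}$ is nef and use quantum cohomology, following [KKPY].
* In higher dimension, the best general criterion I know is Sarkisov's [Sa, Theorem 4.1], which requires $|4K_S+\Delta|\neq\emptyset$. Over $\mathbb P^3$ this means $\deg\Delta\ge16$.
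* Degeneration gives stable irrationality of *very general* members of particular families [AO, HPT].

### New results

**Theorem A.** *Let $X\to S$ be an extremal conic bundle with $\dim S=3$. If $2K_S+\Delta$ is pseudo-effective, then $X$ is not rational.*

Over $\mathbb P^3$ the bound becomes $\deg\Delta\ge8$, with no generality assumption.

**Corollary B.** *Every one of the following fourfolds is irrational:*

1. *a smooth divisor of bidegree $(2,d)$ in $\mathbb P^2\times\mathbb P^3$, for $d\ge3$;*
2. *a double cover of $\mathbb P^1\times\mathbb P^3$ branched in a smooth divisor of bidegree $(2,2d)$, for $d\geq2$;*
3. *a double cover of $(\mathbb P^1)^4$ branched in a smooth divisor of multidegree $(2,2,2,2)$.*

These are conic bundles over $\mathbb P^3$, $\mathbb P^3$ and $(\mathbb P^1)^3$, with discriminants of degree $3d$, $4d$ and $(4,4,4)$. They are extremal by the Lefschetz theorem, so Theorem A applies. The bound in (1) is sharp, since some smooth divisors of bidegree $(2,2)$ are rational [HPT]. In (3), and in (2) with $d=2$, the order is numerically Calabi–Yau: $K_{\mathcal A}\equiv0$.

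In §2 we define integers $\nu_m(Z)\ge0$ and show that $\nu_3$ vanishes on rational fourfolds. Theorem A then follows from a statement valid in all dimensions.

**Theorem C.** *Let $X\to S$ be an extremal conic bundle with $\dim S=m$. If $K_{\mathcal A}$ is pseudo-effective, then $\nu_m(X)\ge\nu_m(S)+1$.*

I do not prove the conjecture for $\dim X\ge5$. There Theorem C reduces it to the vanishing of $\nu_m$ on all smooth projective varieties of dimension less than $m$. Nor do I address the stable irrationality clause of [AO, Conjecture 1.6].

### Method

As in [CKPZ], we follow the part of quantum cohomology that corresponds to $\mathcal A$. Two obstacles arise when $m\ge3$. The discriminant contributes extra even cohomology, and minimal models of $(S,\frac12\Delta)$ can be singular.

We handle the first by replacing $X$ with a quadric bundle of large dimension, using hyperbolic extension [Ku]. For the second, we construct one formal solution of the quantum connection and consider the first curve class $\beta$ at which its logarithm has a multiple pole. We prove two inequalities.

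* $K_{\mathcal A}\cdot\beta\le-2$. This uses extremality, that is, the irreducibility of the double covers describing the ramification of $\mathcal A$.
* $D\cdot\beta\ge0$ for every effective divisor $D$.

So no such $\beta$ exists when $K_{\mathcal A}$ is pseudo-effective. The second inequality is inspired by the minimal-class argument of [HLR] and the master space of [Ir]. The use of formal exponents as rationality obstructions goes back to Kontsevich; see [CCKKM, CHL].

## 2. A birational invariant

Let $Z$ be smooth and projective, and put $H_Z=H^{\rm even}(Z,\mathbb C)$. Classes in $H^{2j}$ have *degree* $j$, and $\deg$ denotes the grading operator. Curve classes are taken in $H_2(Z,\mathbb Q)$.

Let $\star$ be the big quantum product, with Novikov variable $Q$ and formal parameter $\tau\in H_Z$. Write $\partial_a$ for the $\tau$-derivative along $a$, extended linearly to vector fields $a$. Put
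$$E=c_1(Z)+(1-\deg)\tau,\qquad U=E\star,\qquad \mu=\deg-\tfrac12\dim Z .$$
The quantum connection is
$$\nabla_a=\partial_a+z^{-1}a\star,\qquad \nabla=z\partial_z-z^{-1}U+\mu .$$
Its fundamental solution $M=M_Z(\tau)$ has entries in $\mathbb C[z^{-1}][[Q,\tau]]$ and equals $e^{\tau/z}$ at $Q=0$. By [IK, §2.2],
$$M\nabla_a=\partial_aM,\qquad M\nabla=(z\partial_z-z^{-1}c_1(Z)+\mu)M \tag{1}$$
as operators. For $\xi\in H^2(Z)$ we also have the matrix identity
$$M\,(\xi\star)=z\,\xi Q\partial_Q(M)+\xi M, \tag{2}$$
where $\xi Q\partial_Q(Q^d)=(\xi\cdot d)Q^d$.

We use the standard *splitting lemma*: a decomposition of $U$ into blocks with disjoint spectra lifts to a decomposition of $H_Z[[z]]$, preserved by $\nabla$ and by the $\nabla_a$ (see [HYZZ]).

Let $R_Z$ be the $\mathbb C$-algebra generated by the entries of $U$, and let $\mathbb K\supset R_Z$ be an algebraically closed field. Fix $m\geq 1$. For $u\in\mathbb K$, let $\operatorname{Sol}_u$ be the space of $\mathbb K[[z]]$-linear maps
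$$\phi:H_Z\otimes\mathbb K[[z]]\to z^{-m/2}\,\mathbb K((z))\quad\text{such that}\quad \phi\nabla=(z\partial_z-u/z)\phi .$$
Let $\operatorname{Sol}_u^+$ consist of those with values in $z^{1-m/2}\mathbb K[[z]]$. Define
$$\nu_m(Z)=\sum_{u\in\mathbb K}\dim\bigl(\operatorname{Sol}_u/\operatorname{Sol}^+_u\bigr).$$

**Lemma 2.1.** *The dimension of $\operatorname{Sol}_u$ is at most the multiplicity of $u$ as an eigenvalue of $U$. The number $\nu_m(Z)$ does not depend on $\mathbb K$.*

*Proof.* Split the module by the eigenvalues of $U$. Comparing lowest powers of $z$ shows that $\phi\in\operatorname{Sol}_u$ vanishes on summands with eigenvalue different from $u$. A connection of rank $r$ has at most $r$ independent solutions. This proves the first claim.

A solution over $\mathbb K$ is therefore determined by a fixed finite set of its coefficients. Now take a solution over $\mathbb K'\supset\mathbb K$. Applying any $\mathbb K$-linear functional to its coefficients gives a solution over $\mathbb K$. Hence all its coefficients lie in the $\mathbb K$-span of finitely many of them. It follows that $\operatorname{Sol}_u$ and $\operatorname{Sol}_u^+$ commute with extension of $\mathbb K$. ∎

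**Proposition 2.2.** *If $C\subset Z$ is smooth of codimension $r\geq2$, and $\mathcal V$ is a vector bundle of rank $r$ on $Z$, then*
$$\nu_m(\operatorname{Bl}_CZ)=\nu_m(Z)+(r-1)\nu_m(C),\qquad \nu_m(\mathbb P(\mathcal V))=r\,\nu_m(Z).$$

*Proof.* We use [Ir, Theorems 1.1 and 5.18] and [IK, Theorem 1.7]. These identify the quantum connection of $\operatorname{Bl}_CZ$ with the direct sum of pullbacks of those of $Z$ and $r-1$ copies of $C$. They identify that of $\mathbb P(\mathcal V)$ with the sum of $r$ pullbacks of that of $Z$.

The isomorphisms commute with $\nabla$ and are defined over $\mathcal R[[z]]$, where
$$\mathcal R=\mathbb C((\mathfrak q^{-1/N}))[[\bar Q,\tilde\tau]]$$
and $\bar Q$ is the Novikov variable of $Z$. They preserve parity, so we may keep only even classes and parameters. The coefficient ring of the source embeds in $\mathcal R$. On each summand, $Q^d$ is sent to the corresponding monomial in $\bar Q$ times a power of $\mathfrak q$. Its parameter is sent to $\varsigma^\circ+s$, where $\varsigma^\circ$ is independent of $\tilde\tau$ and $s$ is part of a formal coordinate system.

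The definition of $\nu_m$ is additive in direct sums. By Lemma 2.1, it remains to check that this substitution is injective on $R_T$, for $T=Z,C$.

By the divisor and dimension axioms, an element of $R_T$ has the form $\sum_dQ^de^{\tau\cdot d}P_d(\tau)$. Here $P_d$ is a polynomial in the coordinates outside $H^2$. Suppose the element is nonzero, and consider its terms of least degree for an ample class on $Z$. Their images have leading part
$$\sum_d c_d\,e^{s\cdot d}P_d(\varsigma^\circ|_{\bar Q=0}+s),$$
a finite sum with $c_d\ne0$ independent of $s$. This is nonzero, because distinct exponentials are linearly independent. ∎

**Proposition 2.3.** *If $Z$ is a rational smooth projective fourfold, then $\nu_3(Z)=0$.*

*Proof.* First let $T$ have nef canonical class and dimension $n<3$. Let $\tau^0$ be the coordinate of the unit. By the dimension axiom, $U-\tau^0$ raises degrees by at least one, so only $u=\tau^0$ occurs. For $\phi\in\operatorname{Sol}_u$ and $a$ of degree $j$,
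$$\bigl(z\partial_z-(j-\tfrac n2)\bigr)\phi(a)=-z^{-1}\phi((U-u)a).$$
Descending induction on $j$ gives $\operatorname{ord}_z\phi(a)\ge j-\frac n2>-\frac32$. Hence $\nu_3(T)=0$.

Every smooth projective variety of dimension at most two is obtained from such varieties, including the point, by forming projective bundles and blowing up points. So $\nu_3$ vanishes in dimension at most two. By Proposition 2.2 and weak factorization [AKMW], $\nu_3$ is a birational invariant of fourfolds. Finally, $\nu_3(\mathbb P^4)=5\nu_3(\mathrm{pt})=0$. ∎

## 3. From conics to quadrics

From now on $X\to S$ is an extremal conic bundle, $m=\dim S$ and $\nu=\nu_m$. We omit pullbacks from $S$ from the notation.

### 3.1. Hyperbolic extension

Put $(\mathcal E_1,\kappa_1)=(\mathcal E,\kappa)$. For odd $f$, define
$$\mathcal E_{f+2}=\mathcal E_f\oplus\mathcal O\oplus L,\qquad \kappa_{f+2}(v,s,t)=\kappa_f(v)+st .$$
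Let $Y_f=\{\kappa_f=0\}\subset\mathbb P(\mathcal E_f)$. It is smooth of dimension $m+f$, since a singular point of $Y_{f+2}$ would have $s=t=0$ and be singular on $Y_f$.

Blow up $Y_{f+2}$ along the section $[0:0:1]$. The result is the hypersurface $a\kappa_f(v)+st=0$ in a $\mathbb P^1$-bundle over $\mathbb P(\mathcal E_f\oplus\mathcal O)$, with fibre coordinates $[a:t]$. Therefore
$$\operatorname{Bl}_SY_{f+2}\cong\operatorname{Bl}_{Y_f}\mathbb P(\mathcal E_f\oplus\mathcal O),\tag{3}$$
where the centres have codimension $f+2$ and $2$. Proposition 2.2 gives $\nu(Y_{f+2})=\nu(Y_f)+2\nu(S)$, so
$$\nu(Y_f)=\nu(X)+(f-1)\nu(S).\tag{4}$$

Put $\mathsf b_Z(t)=\sum_jb_{2j}(Z)t^j$ and write $\mathsf b_X=(1+t)\mathsf b_S+\mathsf p$. Since $R\pi_*\mathcal O_X=\mathcal O_S$, we have $h^{2,0}(X)=h^{2,0}(S)$. Extremality then gives $b_2(X)=b_2(S)+1$. By Poincaré duality, $\mathsf p$ has terms only in degrees $2,\dots,m-1$. From (3),
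$$\mathsf b_{Y_f}=(1+t+\dots+t^f)\,\mathsf b_S+t^{(f-1)/2}\,\mathsf p.\tag{5}$$

**Fix an odd integer $f>\dim H_X$ and put $Y=Y_f$.** In particular $f>2m+2$. We now write $\pi$ for the projection $Y\to S$.

### 3.2. Cohomology

Let $h=c_1(\mathcal O(1))$ and $x=h+\frac12c_1(L)$. Let $c_i$ be the rational Chern classes of the formal twist $\mathcal E_f\otimes L^{-1/2}$. Then $c_1=-\frac12\Delta$. Set
$$w(y)=\sum_{i=0}^mc_i\,y^{f-i},\qquad w=w(x).$$
On $\mathbb P(\mathcal E_f)$ the projective bundle relation is $x^2w=0$, and $[Y]=2x$. Adjunction gives
$$c_1(Y)=fx-K_{\mathcal A}.\tag{6}$$
For $b\in H_S[y]$, expanding at $y=\infty$ and taking a coefficient,
$$\pi_*b(x)=[y^{-1}]\,\frac{2b(y)}{y\,w(y)}.\tag{7}$$

Thus $\pi_*x^j=0$ for $j<f$, and $\pi_*x^f=2$. So the sum $H_{\rm amb}=\sum_{j=0}^fx^jH_S$ is direct, and the Poincaré pairing on it is nondegenerate. Let $P$ be its orthogonal complement in $H_Y$. By (5),
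$$P\text{ lies in degrees } j \text{ with }\ \tfrac{f+3}2\le j\le\tfrac{f-3}2+m<f-1.\tag{8}$$

By (7), $xw$ is orthogonal to $H_{\rm amb}$. It has degree $f+1$, so $xw=0$ by (8). Hence $H_{\rm amb}$ is the whole image of $H_{\mathbb P(\mathcal E_f)}$. It follows that $P$ pushes forward to zero in $\mathbb P(\mathcal E_f)$, and the self-intersection formula gives $xP=0$.

### 3.3. The vertical quantum product

Since $b_2(Y)=b_2(S)+1$, we may write the Novikov monomial of a class $d$ as $q^{h\cdot d}Q^{\beta}$ with $\beta=\pi_*d$. From now on $Q$ is the Novikov variable of $S$. Fix an ample divisor $\alpha$ on $S$, and put
$$|\beta|=\alpha\cdot\beta,\qquad \Bbbk=\mathbb C((q)).$$
For fixed $\beta$, the number $h\cdot d$ is bounded below on effective classes. So the coefficient of $Q^\beta$ in $\star$ has entries in $\mathbb C[[\tau]]((q))$.

Let $\circ$ be the product $\star$ at $Q=0$. For $\gamma\in H_S$, the operator $\gamma\circ$ is cup product. Indeed, on a space of vertical stable maps of positive degree, $\mathrm{ev}_1^*\gamma$ is pulled back under forgetting the first marking.

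Let $A$ be the algebra $(H_Y\otimes\Bbbk,\circ)$ at $\tau=0$. Subspaces of $H_Y$ are tacitly tensored with $\Bbbk$ when viewed in $A$.

**Lemma 3.1.** *The element $e=\frac12-\frac{w}{4q}$ is an idempotent of $A$, and $x\circ e=0$. Moreover,*
$$A_0:=e\circ A=eH_S\oplus P,\qquad A_+:=(1-e)\circ A=x\circ A .$$
*On $A_+$ the operator $(x\circ)^f-4q$ is nilpotent.*

*Proof.* Let $\ell$ be the class of a vertical line. Define $\Lambda$ by $\int_Y b\,\Lambda a=\langle a,b\rangle_{0,2,\ell}$. It is self-adjoint, $H_S$-linear and of degree $1-f$. For $a$ of degree at most $f$, the dimension and divisor axioms give
$$x\circ a=xa+q\Lambda a .$$

The vertical lines on $Y$ form the zero scheme of a section of $\operatorname{Sym}^2\mathcal U^\vee\otimes L$ on $\operatorname{Gr}(2,\mathcal E_f)$, where $\mathcal U$ is the tautological bundle. Their virtual class is its Euler class [KKP]. This equals $4y_1y_2(y_1+y_2)$, where $y_1,y_2$ are the Chern roots of $\mathcal U^\vee\otimes L^{1/2}$.

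Write $b_i=b(y_i)$ and $w_i=w(y_i)$. Integration along the universal line sends $b(x)$ to $(b_1-b_2)/(y_1-y_2)$. A symmetric polynomial $G(y_1,y_2)$ pushes forward to $S$ as
$$-\tfrac12\,[y_1^{-1}y_2^{-1}]\ \frac{(y_1-y_2)^2\,G}{y_1^2w_1\,y_2^2w_2}.$$
Consequently
$$\begin{aligned}
\pi_*\bigl(b(x)\,\Lambda w\bigr)&=-2\,[y_1^0y_2^0]\,(y_1+y_2)(b_1-b_2)\Bigl(\frac1{w_2}-\frac1{w_1}\Bigr)\\
&=4\,[y^{-1}]\,\frac{b(y)-b(0)}{w(y)}=\pi_*\bigl(2x\,b(x)\bigr),
\end{aligned}$$
where the last step uses (7) and $f>1$. Since $\Lambda w\in H^2(Y)\subset H_{\rm amb}$, we get $\Lambda w=2x$. By self-adjointness, the scalar $\Lambda x^{f-1}$ satisfies $\pi_*(w\,\Lambda x^{f-1})=\pi_*(2x^f)$, so it equals $2$.

Thus $x^{\circ j}=x^j$ for $j<f$, while $x^{\circ f}=x^f+2q$ and $x\circ w=2qx$. It follows that $x\circ e=0$ and
$$4q(1-e)=w+2q=\sum_{i=0}^m c_i\,x^{\circ(f-i)}\ \in\ x\circ A .$$
So $e$ is idempotent and $A_+=x\circ A$. The nilpotence statement follows because $c_1,\dots,c_m$ are nilpotent. Finally, $x\circ P=0$ by (8) and $xP=0$, so $P\subset A_0$. The spaces $x^{\circ j}H_S$ and $P$ span $A$, which gives the formula for $A_0$. ∎

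### 3.4. Returning to $X$

By (6) and Lemma 3.1, at $Q=\tau=0$ the operator $U$ has eigenvalue $0$ on $A_0$. On $A_+$ its eigenvalues are $f\zeta(4q)^{1/f}$, with $\zeta^f=1$. By Hensel's lemma, its characteristic polynomial factors accordingly as $\mathcal P_0\prod_\zeta\mathcal P_\zeta$ over $\Bbbk(q^{1/f})[[\tau,Q]]$.

Let $\mathbb K$ be an algebraic closure of the fraction field of this ring. Let $\nu^0$ be the contribution of the roots of $\mathcal P_0$ to $\nu(Y)$.

**Lemma 3.2.** $\nu(X)=\nu(S)+\nu^0$.

*Proof.* The automorphisms $q^{1/f}\mapsto\zeta q^{1/f}$ extend to $\mathbb K$. They fix $U$ and permute the $\mathcal P_\zeta$ transitively. So these $f$ factors contribute equally, and $\nu(Y)\equiv\nu^0\pmod f$. By (4),
$$\nu(X)\equiv\nu(S)+\nu^0\pmod f .$$
By Lemma 2.1, $\nu^0\le\dim A_0=\dim H_X-\dim H_S$. Both sides of the congruence therefore lie between $0$ and $\dim H_X<f$, so they are equal. ∎

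## 4. A formal solution

Let $\iota:F\hookrightarrow Y$ be a smooth fibre. It is an odd-dimensional quadric, so $H_F$ is spanned by powers of $h$. Hence $\iota^*$ is surjective. It kills $P$, because $P$ is orthogonal to the classes $x^j[F]$. Choose a graded splitting and write $\tau=(\tau',\tau'')$, with $\tau'\in\ker\iota^*$ and $\tau''=\iota^*\tau$. Put
$$R=\mathbb C[[\tau']]((q))[[\tau'']]\subset\Bbbk[[\tau]],\qquad \Phi=M_F(\tau'')^{-1}\,\iota^*M_Y(\tau)=\sum_\beta Q^\beta\Phi_\beta .$$
Nothing here depends on the choice of $F$.

A vertical stable map meeting $F$ lies in $F$. The normal bundle of $F$ is trivial, so the vertical virtual classes restrict to those of $F$. Hence $\Phi_0=\iota^*$.

For $D\in H^2(S)$, equations (1) and (2) and $\iota^*D=0$ give
$$z\,DQ\partial_Q\Phi=\Phi\,(D\star)=z\,\partial_D\Phi.\tag{9}$$
Taking $D=\alpha$, we obtain
$$z|\beta|\,\Phi_\beta-\Phi_\beta\,(\alpha\cup)=\sum_{|\gamma|<|\beta|}\Phi_\gamma\,(\alpha\star)_{\beta-\gamma}.$$
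Since $\alpha\cup$ is nilpotent, induction shows that each $\Phi_\beta$ has entries in $R[z^{-1}]$.

In the small quantum cohomology of $F$ we have $h^{\star(f+1)}=4qh$. So $U_F$ has a simple eigenvalue $u\in\Bbbk[[\tau'']]$ with $u(0)=0$. The splitting lemma gives a corresponding rank-one summand. On it, $\nabla=z\partial_z-u/z+O(z)$. The constant term vanishes because $U_F$ is self-adjoint and $\mu$ is skew.

Projecting to this summand and integrating gives a functional $e^{u/z}\eta$ that intertwines $\nabla_a,\nabla$ with $\partial_a,z\partial_z$. Here
$$\eta:H_F\to\Bbbk[[\tau'',z]],\qquad \eta(1)|_{\tau''=z=0}=1 .$$

Put $\phi=e^{u/z}\eta\,\Phi$. We have $\iota^*c_1(Y)=c_1(F)$ and $\iota^*\mu_Y=(\mu_F-\frac m2)\iota^*$. So (1) yields
$$\phi\nabla_a=\partial_a\phi,\qquad \phi\nabla=(z\partial_z-\tfrac m2)\phi.\tag{10}$$
Define
$$\Psi=\log\phi(1)=\frac uz+\log\eta\Phi(1)=\sum_\beta Q^\beta\Psi_\beta\ \in R((z))[[Q]].$$
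The polar part of $\Psi_0$ is $u/z$. By (10), $\phi(a)=z(\partial_a\Psi)e^\Psi$. For constant $a,b$, it follows that
$$\partial_{a\star b}\Psi=z\,\partial_a\partial_b\Psi+z\,\partial_a\Psi\,\partial_b\Psi.\tag{11}$$
Equations (9) and (10) also give
$$\partial_1\Psi=z^{-1},\qquad (z\partial_z+\partial_E)\Psi=-\tfrac f2,\qquad \partial_D\Psi_\beta=(D\cdot\beta)\Psi_\beta.\tag{12}$$

**Standing assumption for §§5–6.** Some $\Psi_\beta$ has a pole of order at least two at $z=0$. Choose such a $\beta$ with $|\beta|$ minimal; then $\beta\neq0$. Let $k\ge2$ be the order of the pole, and let $0\ne g\in R$ be the coefficient of $z^{-k}$ in $\Psi_\beta$.

## 5. The degree of $K_{\mathcal A}$ on $\beta$

**Proposition 5.1.** *We have $K_{\mathcal A}\cdot\beta\le-k$. Also $g|_{\tau''=0}\neq0$.*

*Proof.* **Step 1: directions in which $g$ is constant.** Put $\chi(a)=\partial_au$. Take the coefficients of $Q^0z^{-1}$ and $Q^\beta z^{-k}$ in (11). By minimality of $\beta$, they give
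$$\chi(a\circ b)=\chi(a)\chi(b),\qquad \partial_{a\circ b}\,g=\chi(a)\,\partial_bg+\chi(b)\,\partial_ag.\tag{13}$$
From (12) we get $\chi(1)=1$, $\chi(E)=u$ and $\partial_1g=0$. At $\tau=0$, equation (6) then gives $\chi(x)=0$, and so $\chi(e)=1$.

Lift $e$ to an idempotent $e(\tau)$ for $\circ$ over $\Bbbk[[\tau]]$. Then $\chi(e(\tau))=1$. If a vector field $a$ satisfies $e(\tau)\circ a=0$, then (13) gives $\chi(a)=0$ and $\partial_ag=0$.

Let $g_r$ be the nonzero homogeneous term of $g$ of least order in $\tau$. By what we have just shown, $g_r$ is invariant under translation by $A_+$ and by $\Bbbk\cdot1$. Put
$$V=eH_S^{>0}\oplus P .$$
Then $A=A_+\oplus\Bbbk\cdot1\oplus V$, so $g_r|_V\ne0$. Since $\iota^*V=0$, this proves the second assertion.

**Step 2: homogeneity.** Put $\xi(\tau)=e(\tau)\circ x$. Then $\xi(0)=0$, and $\partial_xg=\partial_\xi g$ by Step 1. By (12), $\partial_Eg=kg$. Using (6) and the last equation of (12), this becomes
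$$(k+K_{\mathcal A}\cdot\beta)\,g=f\,\partial_\xi g+\partial_{(1-\deg)\tau}\,g .$$
The vector field on the right vanishes at $0$. Let $\Pi$ be the projection $e(\tau)\circ$. Take terms of order $r$ and use invariance under $A_+$. We obtain
$$(k+K_{\mathcal A}\cdot\beta)\,g_r(v)=(\partial_{Tv}\,g_r)(v),\qquad Tv:=\Pi\bigl(f\,\partial_v\xi+v-\deg v\bigr)\big|_{\tau=0}.\tag{14}$$

**Step 3: the operator $T$.** Let $C_a=a\circ$. For constant $a,b$ we have $\partial_aC_b=\partial_bC_a$. Hence, for constant $v\in A_0$,
$$\partial_v\xi=(\partial_xC_v)e+C_x\partial_ve=(\partial_x\Pi)v-v\circ\partial_xe+C_x\partial_ve .$$
Evaluate at $\tau=0$ and apply $\Pi$. The first term vanishes because $\Pi(\partial_x\Pi)\Pi=0$. The last vanishes because $\Pi C_x=0$.

By the divisor axiom, moving $\tau$ from $0$ along $x$ rescales $q$. So at $\tau=0$,
$$\partial_xe=q\partial_q\Bigl(\frac12-\frac w{4q}\Bigr)=\frac12-e .$$
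Therefore $\Pi\,\partial_v\xi=v/2$.

If $v\in P$ has degree $j$, then
$$Tv=(\tfrac f2+1-j)\,v .$$
This eigenvalue is negative by the lower bound in (8), which came from extremality.

If $v=e\gamma$, with $\gamma\in H_S$ of degree $j\ge1$, then $\deg v=jv-f(\frac12-e)\gamma$. So $\Pi\deg v=(j+\frac f2)v$, and
$$Tv=(1-j)\,v .$$

Thus $T$ preserves $V$ and is diagonalizable there, with eigenvalues at most $0$. The induced derivation on polynomials on $V$ also has eigenvalues at most $0$. Since $g_r|_V\neq0$, equation (14) gives $k+K_{\mathcal A}\cdot\beta\le0$. ∎

## 6. The degree of an effective divisor on $\beta$

**Proposition 6.1.** *For every effective divisor $D$ on $S$, we have $D\cdot\beta\ge0$.*

We will find $\lambda^{D\cdot\beta}g$ inside an equivariant theory that is polynomial in the equivariant parameter $\lambda$.

*Proof.* **Step 1: an auxiliary variety.** Choose $F$ over a point outside $D$. Let $N$ be the total space of $\pi^*\mathcal O(-D)$, with $\mathbb C^*$ scaling the fibres. The equation of $D$ defines a fibrewise linear function $t:N\to\mathbb C$.

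Take the closure of the graph of $t$ in $\mathbb P(N\oplus\mathcal O)\times\mathbb P^1$. Resolve it equivariantly without changing its smooth locus. This gives a smooth projective $\mathbb C^*$-variety $W$ containing $N$ as an open subset, with equivariant morphisms
$$p:W\to Y,\qquad t:W\to\mathbb P^1 .$$
The zero section $Y$ is a fixed component, with normal bundle $N$. Over $S\setminus D$, the map $(p,t):W\to Y\times\mathbb P^1$ is an isomorphism.

Let $\theta\in\ker\iota^*$ be a formal parameter, and let $J=M_W(p^*\theta)1$ be the equivariant $J$-function. Write $\mathsf Q^d$ for the Novikov monomials of $W$, and set to zero those of positive degree over $\mathbb P^1$. For a curve class $\gamma$ on $S$, the *$\gamma$-part* of a series is the sum of its terms with $\pi_*p_*d=\gamma$. Fix an ample class $\omega$ on $W$.

**Step 2: polynomiality.** We claim:

(a) *The coefficient of each monomial in $\mathsf Q,\theta$ in $J|_F$ lies in $H_F\otimes\mathbb C[\lambda,z^{-1}]$. The $0$-part of $J|_F$ is $M_F(0)1$.*

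Since $W$ is projective, the coefficients lie in $H_F\otimes\mathbb C[\lambda][[z^{-1}]]$. They are obtained by pushing forward powers of the cotangent class $\psi$ from stable maps whose last marking lies on $F$.

Such a map has image in $t^{-1}(0)$, which coincides with $Y$ near $F$. So the component carrying that marking is contracted or maps into $Y$. On fixed loci, $\psi$ therefore has weight zero and is nilpotent. By localization, each coefficient is a polynomial in $z^{-1}$.

A map contributing to the $0$-part lies in $F$. The normal bundle of $F$ in $W$ is trivial as a vector bundle, and $\theta|_F=0$. This proves (a).

**Step 3: comparison with $Y$.** We use the following known results.

* The restriction of an equivariant $J$-function to a fixed component, expanded at $z=0$, gives a point of the Givental cone of that component twisted by the inverse equivariant Euler class of its normal bundle. See [Br], [FL, Theorem 3.5(1)] and [Ir, §4].
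* Quantum Riemann–Roch identifies the twisted cone with the untwisted one, which is swept out by the spaces $zM_Y(\sigma)H_Y[[z]]$ [CG]. We suppress the customary sign change of $z$.

Factoring $\lambda$ out of the Euler class $\lambda-D$ rescales the Novikov monomial of a class $d$ by $\lambda^{D\cdot d}$. With $B=\mathbb C((\lambda^{-1}))[[\theta]]$, the two results therefore give:

(b) *There are $\sigma\in H_Y\otimes B[[\mathsf Q]]$ and $v\in H_Y\otimes B[[\mathsf Q,z]]$ such that*
$$J|_Y=\Gamma\cdot M_Y(\sigma)\,v,\qquad \Gamma=\exp\sum_{\substack{i,j\ge0\\ i+j\ge2}}c_{ij}\,D^iz^{j-1}\lambda^{1-i-j}.$$
*Here the $c_{ij}$ are rational constants, and in $M_Y$ the Novikov monomial of $d$ is replaced by $\lambda^{D\cdot d}\mathsf Q^d$. At $\mathsf Q=0$,*
$$\sigma=\theta+\delta,\qquad \delta=-\sum_{i\ge2}c_{i0}D^i\lambda^{1-i}.$$

The last formula comes from $J|_Y=e^{\theta/z}$ at $\mathsf Q=0$. Since $D|_F=0$, the restriction $\Gamma_F=\iota^*\Gamma$ is a scalar in $1+(z/\lambda)\mathbb C[[z/\lambda]]$.

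Let $\sigma_0$ and $v_0$ be the $0$-parts. We claim that $\iota^*\sigma_0=0$. By (a), (b) and $\Phi_0=\iota^*$,
$$M_F(0)1=M_F(\iota^*\sigma_0)\,\tilde v,\qquad \tilde v=\Gamma_F\,\iota^*v_0 .$$
At $\mathsf Q=0$ the pair $(\iota^*\sigma_0,\tilde v)$ equals $(0,1)$. Suppose it differs from $(0,1)$, and let $d$ be a class of least $\omega$-degree where it does. The coefficient of $\mathsf Q^d$ gives $z^{-1}(\iota^*\sigma_0)_d+\tilde v_d=0$. As $\tilde v$ has no pole in $z$, both terms vanish, a contradiction.

**Step 4: coefficient rings.** For an effective class $\gamma$ on $S$, let $B_\gamma$ consist of the sums $\sum b_d\mathsf Q^d$, with $b_d\in B$, over classes $d\in H_2(W,\mathbb Q)$ mapping to $\gamma$. We require finitely many terms below any bound on $\omega\cdot d$. Put
$$\mathcal B=\prod_\gamma B_\gamma((z)).$$
This is a ring. It contains $\Bbbk((z))$, with $q=\mathsf Q^\ell$. Let $\mathcal B^+$ be the subring defined using $\mathbb C[\lambda][[\theta]]$ in place of $B$.

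Let $\hat\gamma\in H_2(Y,\mathbb Q)$ be the lift of $\gamma$ with $h\cdot\hat\gamma=0$. The substitutions $\tau\mapsto\sigma$ and $Q^\gamma\mapsto\lambda^{D\cdot\gamma}\mathsf Q^{\hat\gamma}$ define a ring homomorphism
$$\mathsf s:\ \mathbb C[[\tau']]((q))((z))[[\tau'',Q]]\longrightarrow\mathcal B .$$
Substitution in $\tau'$ converges because, at $\mathsf Q=0$, the coordinates of $\sigma$ lie in the maximal ideal of $\mathbb C[[\theta,\lambda^{-1}]]$. The sum over powers of $q$ converges in $\omega$-degree. Substitution in $\tau''$ and $Q$ converges in $|\gamma|$, because $\iota^*\sigma_0=0$.

Put $G=M_F(0)^{-1}M_F(\tau'')$ and $\eta_0=\eta|_{\tau''=0}$. The equations $z\partial_aG=G\,(a\star)$ and $G(0)=1$ show that $G$ has entries in $\mathbb C[q,z^{-1}][[\tau'']]$. They also show that $\eta_0G=e^{u/z}\eta$, since both sides solve the same equations with the same initial value. Hence $\phi=\eta_0G\Phi$.

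**Step 5: the leading pole.** By (b),
$$\Theta:=M_F(0)^{-1}J|_F=\Gamma_F\;\mathsf s(G\Phi)\,v .$$
The right side lies in $H_F\otimes\mathcal B$. By (a), $\Theta$ lies in $H_F\otimes\mathcal B^+$ and has $0$-part $1$. Write $v=\sum v^ia_i$ in a basis of $H_Y$. Applying $\eta_0$ gives
$$\eta_0(\Theta)=\mathsf s(e^\Psi)\,\Xi,\qquad \Xi=\Gamma_F\sum_iv^i\,\mathsf s(z\,\partial_{a_i}\Psi).$$
Both $\eta_0(\Theta)$ and $\mathsf s(e^\Psi)$ have $0$-part $\eta_0(1)\in1+z\Bbbk[[z]]$. So $\Xi$ has $0$-part $1$, and we may take logarithms:
$$\mathsf s(\Psi)+\log\Xi=\log\eta_0(\Theta)\in\mathcal B^+.\tag{15}$$

By minimality of $\beta$, the $\gamma$-part of $\Xi$ has no pole in $z$ when $|\gamma|<|\beta|$. Its $\beta$-part has a pole of order at most $k-1$. The same then holds for $\log\Xi$. The terms $\Psi_\gamma$ with $|\gamma|<|\beta|$ contribute at most simple poles to $\mathsf s(\Psi)$. So the coefficient of $z^{-k}$ in the $\beta$-part of (15) is exactly
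$$\lambda^{D\cdot\beta}\,\mathsf Q^{\hat\beta}\,g(\sigma_0).$$

By Proposition 5.1, we can write $g|_{\tau''=0}=q^j\bar g(\tau')+O(q^{j+1})$ with $\bar g\neq0$. Taking the coefficient of $\mathsf Q^{\hat\beta+j\ell}$, we conclude that
$$\lambda^{D\cdot\beta}\,\bar g(\theta+\delta)\in\mathbb C[\lambda][[\theta]].$$
But $\bar g(\theta+\delta)=\bar g(\theta)+O(\lambda^{-1})$ and $\bar g(\theta)\ne0$. Therefore $D\cdot\beta\ge0$. ∎

## 7. Proofs of the theorems

**Proof of Theorem C.** Suppose some $\Psi_\beta$ has a multiple pole, and choose $\beta$ as in §4. Proposition 5.1 gives $K_{\mathcal A}\cdot\beta\le-2$. By Proposition 6.1, $\beta$ is nonnegative on effective divisors, hence on all pseudo-effective classes. This is a contradiction.

Therefore $\Psi=\hat u/z+\Psi^{\rm reg}$, with
$$\hat u\in\Bbbk[[\tau,Q]],\qquad \Psi^{\rm reg}\in\Bbbk[[\tau,Q]][[z]],$$
both vanishing at the origin. Put $\tilde\phi=z^{-m/2}e^{-\hat u/z}\phi$. Then
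$$\tilde\phi(a)=z^{-m/2}\,(z\,\partial_a\Psi)\,e^{\Psi^{\rm reg}}\ \in\ z^{-m/2}\,\Bbbk[[\tau,Q]][[z]].$$
By (10), $\tilde\phi\nabla=(z\partial_z-\hat u/z)\tilde\phi$. The value $\tilde\phi(1)$ has order exactly $-m/2$. So $\tilde\phi$ is nonzero in $\operatorname{Sol}_{\hat u}/\operatorname{Sol}^+_{\hat u}$.

By Lemma 2.1, $\hat u$ is an eigenvalue of $U$. It vanishes at $Q=\tau=0$, so it is a root of $\mathcal P_0$. Hence $\nu^0\ge1$, and Lemma 3.2 gives $\nu_m(X)\ge\nu_m(S)+1$. ∎

**Proof of Theorem A.** Theorem C gives $\nu_3(X)\ge1$. By Proposition 2.3, $X$ is not rational. ∎
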